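\documentclass[10pt,reqno]{amsart}

\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\rn}{\RR^N}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Pol}{{\sf P}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\abs}{abs}

\numberwithin{equation}{section}

\begin{document}

\title[Ellipsoid characterizations]{Ellipsoid characterizations in stable vectorial overdetermined problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the smooth stable solutions with bounded gradient of the vectorial Bernoulli problem, in exterior domains of any dimension and in arbitrary domains of the plane. They are rotated gradients of global solutions of the obstacle problem, so that a compact free boundary is an ellipsoid. It follows that the ball is the only local minimizer of the mean polarization among smooth conductors of given volume. The proofs rest on an integral identity for $S_2$ and on one pointwise matrix inequality.
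\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the shape of the smooth open sets $D\subset\rn$, $N\ge2$, which carry a solution $u:\overline D\to\RR^m$ of the overdetermined system
\begin{equation}\label{pb}
\begin{cases}
\Delta u=0 & \text{in } D,\\
u=0 & \text{on } \pa D,\\
|u_\nu|=1 & \text{on } \pa D,
\end{cases}
\end{equation}
where $\nu$ is the unit normal pointing into $D$. System \eqref{pb} is known as the \emph{vectorial Bernoulli problem}. It is the Euler--Lagrange system of the Alt--Caffarelli energy $\int_D(|\nabla u|^2+1)\,dx$, and it is the model for the boundary of an optimal shape when the cost depends on several state functions (see \cite{CSY,KL,MTV}).

For $m=1$, overdetermined problems have been studied since Serrin \cite{Se} by moving planes, and since Weinberger \cite{We} by integral identities. For exterior domains we refer to \cite{Re} for the first method and to \cite{BC} for the second. For $m\ge2$ the picture is different. The Neumann condition couples the components, which may change sign, and one cannot expect radial symmetry: the exterior of \emph{every} ellipsoid carries a solution with $m=N$.

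These solutions come from a classical question in electrostatics. The \emph{polarization tensor} of a conductor $\Omega\subset\rn$, $N\ge3$, is the symmetric matrix given by
\begin{equation}\label{defP}
\langle \Pol(\Omega)e,e\rangle=\min\Big\{\int_{\rn}|\nabla v-e|^2dx\ :\ v-\langle e,x\rangle\in \dot H^1(\rn),\ v\text{ is constant on }\Omega\Big\}.
\end{equation}
(In \cite{PS} the integral is taken outside $\Omega$, which subtracts $|\Omega|\,Id$.) P\'olya and Szeg\H{o} \cite{PS} conjectured that the ball minimizes $\tr\Pol$ for given volume, and the corresponding inequality was proved by Schiffer \cite{Sch}. The minimizers of the dielectric version of the problem were characterized by Kang and Milton \cite{KM} (see also Liu \cite{Liu}). Recently Siclari and Velichkov \cite{SV} identified ellipsoids as the minimizers of a global vectorial Bernoulli problem with a linear datum.

All these results concern \emph{global} minimizers. They leave open whether there are other shapes which are optimal only under small deformations of the boundary, or more generally other \emph{stable} solutions of \eqref{pb}. For the perimeter the analogous question is answered by the theorem of Barbosa and do Carmo \cite{BdC}, and for Serrin's problem in unbounded domains by Eichmair and Koerber \cite{EK}. For \eqref{pb} with $m=1$, stable solutions are flat in $\RR^2$ and in $\RR^3$ (see \cite{KW} and \cite{CFFS}). The scalar theory uses the stability inequality of \cite{CJK} with scalar test functions, such as $|\nabla u|$. For $m\ge2$ that inequality is false, already for the ball, and to our knowledge no classification of stable solutions was available. Here we give one for exterior domains, for all $N$ and $m$, and for all domains when $N=2$.

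Some definitions are needed for the statements. Let $H$ be the tangential divergence of $\nu$, so that $H=N-1$ when $D$ is the exterior of the unit ball, and set
\begin{equation}\label{defQ}
Q(\psi)=\int_D|\nabla\psi|^2dx-\int_{\pa D}H|\psi|^2d\sigma .
\end{equation}
A solution of \eqref{pb} is \emph{stable} if
\begin{equation}\label{stab}
\begin{gathered}
Q(\psi)\ge0\quad\text{for every compactly supported Lipschitz map }\psi:\overline D\to\RR^m\\
\text{which is parallel to }u_\nu\text{ on }\pa D.
\end{gathered}
\end{equation}
This means that the second variation of the energy is nonnegative (Lemma \ref{lem_var}). By a \emph{global solution of the obstacle problem} we mean a convex function $w\in C^{1,1}(\rn)$ such that $w\ge0$ and $\Delta w=\chi_{\{w>0\}}$.

Our first result is about exterior domains.

\begin{theorem}\label{thm_ext}
Let $N\ge2$, $m\ge1$, and let $\Omega\subset\rn$ be a nonempty bounded open set with smooth boundary. Assume that \eqref{pb} has a stable solution $u$ with bounded gradient in $D=\rn\setminus\overline\Omega$.

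Then $\Omega$ is an ellipsoid. Moreover $m\ge N$ and $u=R\,\nabla w$, where $R:\rn\to\RR^m$ is a linear isometry and $w$ is a global solution of the obstacle problem with $\{w=0\}=\overline\Omega$.
\end{theorem}

No assumption is made on the topology or the convexity of $\Omega$, nor on the rank of $\nabla u$ at infinity. Conversely, every ellipsoid occurs.

Theorem \ref{thm_ext} implies that the problem of P\'olya and Szeg\H{o} has no local minimizers besides the global ones. We call $\Omega$ a \emph{local minimizer} of a shape functional $F$ if there are $k\in\mathbb N$ and $\ep>0$ such that $F(\Omega)\le F(\Phi(\Omega))$ for every smooth diffeomorphism $\Phi$ of $\rn$ with $\|\Phi-id\|_{C^k(\overline\Omega)}<\ep$ and $|\Phi(\Omega)|=|\Omega|$.

\begin{theorem}\label{thm_pol}
Let $N\ge3$ and let $B\neq0$ be a symmetric positive semidefinite matrix. Let $\Omega$ be a nonempty bounded open set with smooth boundary which is a local minimizer of $\tr(B\,\Pol(\cdot))$.

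Then $B$ is positive definite, $\Omega$ is an ellipsoid, and $\Omega$ is a global minimizer for its volume. If $B=Id$, then $\Omega$ is a ball.
\end{theorem}

In the plane the free boundary need not be compact.

\begin{theorem}\label{thm_plane}
Let $D\subsetneq\RR^2$ be a domain with smooth boundary and let $u$ be a stable solution of \eqref{pb} with bounded gradient. Then $\RR^2\setminus D$ is a half-plane, or a convex region bounded by an ellipse or a parabola.
\end{theorem}

The three theorems are consequences of a single criterion. For $m\times N$ matrices $G$ and $R$ we set
\begin{equation}\label{defe}
e_R(G)=\big|(GG^T)^{1/2}-GR^T\big|^2+\big|(G^TG)^{1/2}-G^TR\big|^2 .
\end{equation}
This quantity measures how far $R$ is from the rotation in the polar decomposition of $G$.

\begin{theorem}\label{thm_gen}
Let $D\subsetneq\rn$ be a domain with smooth boundary and let $u$ solve \eqref{pb}. The following are equivalent.
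\begin{itemize}
\item[(a)] $u$ is stable, and there is a constant matrix $R$ such that
\begin{equation}\label{growth}
\int_{D\cap B_\rho}e_R(\nabla u)\,dx=O(\rho^2)\qquad\text{as }\rho\to\infty .
\end{equation}
\item[(b)] $D=\{w>0\}$ and $u=R\,\nabla w$, where $w$ is a global solution of the obstacle problem and $R$ is a linear map which is isometric on the span of the values of $\nabla w$.
\end{itemize}
\end{theorem}

Neither stability nor the bound on the gradient can be removed from Theorems \ref{thm_ext} and \ref{thm_plane} (see Appendix \ref{app}). We do not know whether $\tr\Pol$ has critical shapes other than the ball. If it has, they are unstable.

\subsection{Scheme of the proofs}
From the Jacobian matrix of $u$ we form the two symmetric matrices
\begin{equation}\label{defSM}
S=(\nabla u\,\nabla u^T)^{1/2},\qquad M=(\nabla u^T\nabla u)^{1/2}.
\end{equation}
On $\pa D$ we have $S=u_\nu\otimes u_\nu$ and $M=\nu\otimes\nu$. Thus the columns of $S$ satisfy the boundary condition in \eqref{stab}, while the columns of $M$ are normal to $\pa D$. We proceed as follows.

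\begin{itemize}
\item[\emph{Step 1}.] A pointwise inequality for the absolute value of a matrix shows that $Q(S)+Q(M)\le0$ for every solution of \eqref{pb}, up to an error due to localization (Lemma \ref{lem_key}). Stability gives $Q(S)\ge0$. By the integral identity for $S_2$, $Q(M)$ is the squared $L^2$ norm of the divergence and the curl of $M$. This yields an estimate for the gradient of $\tr M$ (Corollary \ref{cor_cacc}).
\item[\emph{Step 2}.] Under \eqref{growth} the error disappears, and $\tr M$ is constant (Lemma \ref{lem_const}).
\item[\emph{Step 3}.] The maximum principle then forces the rotation in the polar decomposition of $\nabla u$ to be constant. Hence $u$ is a rotated gradient (Lemma \ref{lem_grad}), and the shape of $D$ is given by the known classification for the obstacle problem.
\end{itemize}

Several ingredients are borrowed. The identity for $S_2$ is a form of Reilly's formula \cite{Rei}. Its use in overdetermined problems, together with one pointwise inequality, comes from \cite{BNST}; for non-symmetric Jacobian matrices, as here, see \cite{CS,BC}. The Lipschitz property of the absolute value is due to Araki and Yamagami \cite{AY}. For $m=1$, $S=|\nabla u|$ is the test function of Sternberg and Zumbrun \cite{SZ}. The sum of the singular values $\tr M$ appears in the relaxation of the energy by Kohn and Strang \cite{KS}. The new point is the joint use of $S$ and $M$ in the second variation.

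\subsection*{Organization of the paper}
Section \ref{sect_misc} collects the notation, the matrix inequality, the identity for $S_2$ and the results we quote on the obstacle problem. In Section \ref{sect_prelim} we compute the second variation and find elements of its kernel. Step 1 is carried out in Section \ref{sect_step1}, and Steps 2 and 3 in Section \ref{sect_final}. Appendix \ref{app} contains examples on the role of the assumptions.

\section{Miscellanea}\label{sect_misc}

\subsection{Notation}
Smooth means $C^\infty$, and an open set with smooth boundary lies locally on one side of it. A domain is a nonempty connected open set. Solutions of \eqref{pb} are smooth up to $\pa D$. The matrix $\nabla u$ has entries $\pa_ju^i$, and we write $\xi=u_\nu$, so that
\begin{equation}\label{bdry}
\nabla u=\xi\otimes\nu,\qquad|\xi|=1\qquad\text{on }\pa D .
\end{equation}
For matrices we set $A:A'=\tr(A^TA')$ and $|A|^2=A:A$. The bilinear form associated with $Q$ is
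\[
Q(\psi,\psi')=\int_D\sum_k\langle\pa_k\psi,\pa_k\psi'\rangle\,dx-\int_{\pa D}H\langle\psi,\psi'\rangle\,d\sigma .
\]
It is defined for locally Lipschitz maps on $\overline D$ with values in any Euclidean space, provided one of them has compact support. For matrix valued maps it is the sum of the contributions of the columns.

We shall use the following approximation. Let $n$ be a smooth unit vector field along $\pa D$, smoothly extended to $\overline D$, and let $\psi$ be Lipschitz, compactly supported and parallel to $n$ on $\pa D$. Then $\psi-\langle\psi,n\rangle n\in H^1_0(D)$. By approximating this map and the function $\langle\psi,n\rangle$ separately, we see that $\psi$ is the $H^1$ limit of smooth maps which are parallel to $n$ on $\pa D$ and are supported in a fixed compact set. In particular, it is enough to check \eqref{stab} for smooth $\psi$.

\subsection{Absolute value of a matrix}
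Let $G=\sum_a\lambda_a\,p_a\otimes q_a$ be a singular value decomposition of an $m\times N$ matrix, with $\lambda_a>0$ and with $\{p_a\}$, $\{q_a\}$ orthonormal. We set
\[
\|G\|_*=\sum_a\lambda_a=\tr\,(G^TG)^{1/2}.
\]
If $R$ has operator norm at most $1$, then $R:G=\sum_a\lambda_a\langle p_a,Rq_a\rangle\le\|G\|_*$. When equality holds we call such an $R$ a \emph{polar factor} of $G$. This happens exactly when $Rq_a=p_a$ and $R^Tp_a=q_a$ for all $a$. Hence a polar factor exists, and each polar factor satisfies
\begin{equation}\label{polar}
R^TG=(G^TG)^{1/2},\qquad G=R\,(G^TG)^{1/2},\qquad e_R(G)=0 .
\end{equation}

For a symmetric matrix $X$ we write $\abs X=(X^2)^{1/2}$. If $X$ and $X'$ have orthonormal eigenvectors $f_a$ and $f'_b$, with eigenvalues $x_a$ and $x'_b$, then
\begin{equation}\label{AY}
|\abs X-\abs X'|^2=\sum_{a,b}(|x_a|-|x_b'|)^2\langle f_a,f'_b\rangle^2\le\sum_{a,b}(x_a-x_b')^2\langle f_a,f'_b\rangle^2=|X-X'|^2
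\end{equation}
(see \cite{AY}). The next lemma refines the infinitesimal version of \eqref{AY}. It is the pointwise inequality on which our argument is based.

\begin{lemma}\label{lem_abs}
Let $X$ be a smooth map from an open subset of $\rn$ to the symmetric matrices, and let $Y=\abs X$. At a point where $Y$ is differentiable, and for every $k$, we have $|\pa_kY|\le|\pa_kX|$ and
\begin{equation}\label{ineq_abs}
\big|(X\,\pa_kY-Y\,\pa_kX):T\big|\le\big(|\pa_kX|^2-|\pa_kY|^2\big)^{1/2}\,|Y-XT|
\end{equation}
for every symmetric matrix $T$.
\end{lemma}

\begin{proof}
We use an orthonormal basis in which $X$ is diagonal at the given point, with eigenvalues $x_a$. Differentiating $Y^2=X^2$ gives
\[
(|x_a|+|x_b|)(\pa_kY)_{ab}=(x_a+x_b)(\pa_kX)_{ab}.
\]
If $z$ belongs to the kernel of $X$ at the point, then the nonnegative function $\langle Yz,z\rangle$ vanishes there, and so $\langle\pa_kYz,z\rangle=0$. Since $\pa_kY$ is symmetric, $(\pa_kY)_{ab}=0$ whenever $x_a=x_b=0$. Therefore
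\[
(\pa_kY)_{ab}=\theta_{ab}(\pa_kX)_{ab},\qquad\theta_{ab}=\frac{x_a+x_b}{|x_a|+|x_b|}\in[-1,1],
\]
with the convention $0/0=0$. In particular
\[
|\pa_kX|^2-|\pa_kY|^2=\sum_{a,b}(1-\theta_{ab}^2)(\pa_kX)_{ab}^2\ge0 .
\]

The entries of $X\,\pa_kY-Y\,\pa_kX$ are $(x_a\theta_{ab}-|x_a|)(\pa_kX)_{ab}$, and
\[
(x_a\theta_{ab}-|x_a|)^2=|x_ax_b|\,(1-\theta_{ab}^2).
\]
Indeed, both sides vanish if $x_ax_b\ge0$, and both equal $4x_a^2x_b^2/(|x_a|+|x_b|)^2$ otherwise. In particular the diagonal entries are zero. Now \eqref{ineq_abs} follows from the Cauchy--Schwarz inequality, because the symmetry of $T$ gives
\[
\sum_{a\ne b}|x_ax_b|\,T_{ab}^2\le\sum_{a\ne b}x_a^2\,T_{ab}^2=\sum_{a\ne b}(Y-XT)_{ab}^2\le|Y-XT|^2 .\qedhere
\]
\end{proof}

To apply the lemma to rectangular matrices we set
\begin{equation}\label{hat}
\widehat G=\begin{pmatrix}0&G\\G^T&0\end{pmatrix},\qquad\text{so that}\qquad
\abs\widehat G-\widehat G\widehat R=\begin{pmatrix}(GG^T)^{1/2}-GR^T&0\\0&(G^TG)^{1/2}-G^TR\end{pmatrix}.
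\end{equation}
Thus $e_R(G)=|\abs\widehat G-\widehat G\widehat R|^2$, and by \eqref{AY} the function $G\mapsto e_R(G)^{1/2}$ is Lipschitz.

\subsection{The elementary symmetric function $S_2$}
For a square matrix $W$, let $S_2(W)=\frac12\big((\tr W)^2-\tr(W^2)\big)$. For a vector field $V$ with values in $\rn$ we collect the divergence and the curl in
\[
\cD V=\Big(\diver V,\ (\pa_iV^j-\pa_jV^i)_{i<j}\Big).
\]
Then $|\cD V|^2=|\nabla V|^2+2S_2(\nabla V)$. Moreover, by Lagrange's identity,
\begin{equation}\label{leibniz}
|\cD(\eta V)-\eta\,\cD V|=|\nabla\eta|\,|V|
\end{equation}
for every scalar function $\eta$.

\begin{lemma}\label{lem_S2}
Let $V:\overline D\to\rn$ be Lipschitz, compactly supported and parallel to $\nu$ on $\pa D$. Then
\[
Q(V)=\int_D|\cD V|^2dx .
\]
\end{lemma}

\begin{proof}
By approximation we may take $V$ smooth, with $V=\varphi\nu$ on $\pa D$. We have
\[
2S_2(\nabla V)=\diver\big(V\diver V-(\nabla V)V\big).
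\]
On $\pa D$ the normal component of the field in brackets is $\varphi\,(\diver V-\langle(\nabla V)\nu,\nu\rangle)$. The second factor is the tangential divergence of $\varphi\nu$, which equals $H\varphi$. Since $\nu$ points into $D$, we get $\int_D2S_2(\nabla V)\,dx=-\int_{\pa D}H\varphi^2d\sigma$, and the assertion follows.
\end{proof}

\subsection{Global solutions of the obstacle problem}
We quote the following classification. The bounded case goes back to Dive \cite{Di} and is proved in \cite{DF,FS} in every dimension. The planar case is due to Sakai \cite{Sa}, and the general case to Eberle, Figalli and Weiss \cite{EFW}.

\begin{theorem}\label{thm_obst}
Let $w$ be a global solution of the obstacle problem, $w\not\equiv0$, such that $\{w=0\}$ has nonempty interior. Then $\{w=0\}$ is a half-space, an ellipsoid, a paraboloid, or a cylinder whose base is an ellipsoid or a paraboloid.
\end{theorem}

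We only need the bounded and the planar cases. The general one lists the domains in Theorem \ref{thm_gen}\,(b).

We also recall that every ellipsoid $E$ is the zero set of a global solution $w$ (see \cite{DF}). By Liouville's theorem, $w$ is the sum of the Newtonian potential of $E$ and a quadratic polynomial. If $a_1,\dots,a_N$ are the semi-axes, the classical formula for the potential inside $E$ then shows that $\nabla^2w$ tends at infinity to a matrix $L$ with trace $1$ and eigenvalues
\begin{equation}\label{demag}
L_i=\frac{a_1\cdots a_N}{2}\int_0^\infty\frac{ds}{(a_i^2+s)\prod_j(a_j^2+s)^{1/2}} .
\end{equation}
So $L$ is positive definite, and it is a multiple of the identity only if $E$ is a ball.

\section{Preliminary results}\label{sect_prelim}

\subsection{First and second variation}
Let $u$ be harmonic in $D$, smooth up to the boundary and zero on $\pa D$. Take $F\in C_c^\infty(\rn;\rn)$ and $\zeta\in C_c^\infty(\overline D;\RR^m)$ with $\zeta=0$ on $\pa D$, both supported in a ball $B_\rho$. For small $t$ we set
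\begin{equation}\label{defj}
\Phi_t=id+tF,\quad D_t=\Phi_t(D),\quad v_t=(u+t\zeta)\circ\Phi_t^{-1},\quad j(t)=\int_{D_t\cap B_\rho}(|\nabla v_t|^2+1)\,dx .
\end{equation}
The following computation is well known for $m=1$ (see \cite{CJK}).

\begin{lemma}\label{lem_var}
We have $j'(0)=0$ for all $F$ and $\zeta$ if and only if $u$ solves \eqref{pb}. In this case
\[
j''(0)=2\,Q(\psi),\qquad\psi=\zeta-(\nabla u)F,
\]
and $u$ is stable if and only if $j''(0)\ge0$ for all $F$ and $\zeta$.
\end{lemma}

\begin{proof}
Let $\nu_t$ be the normal to $\pa D_t$ pointing into $D_t$, let $s_t$ be the velocity of $\pa D_t$ in the direction $\nu_t$, and let $\dot v_t=\pa_tv_t$. Since $v_t=0$ on $\pa D_t$, there we have $\dot v_t=-s_t\,\pa_{\nu_t}v_t$ and $|\pa_{\nu_t}v_t|=|\nabla v_t|$. The transport formula and an integration by parts give
\begin{align*}
j'(t)&=2\int_{D_t}\nabla v_t:\nabla\dot v_t\,dx-\int_{\pa D_t}(|\nabla v_t|^2+1)\,s_t\,d\sigma\\
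&=-2\int_{D_t}\langle\Delta v_t,\dot v_t\rangle\,dx+\int_{\pa D_t}(|\nabla v_t|^2-1)\,s_t\,d\sigma .
\end{align*}
As $\Delta u=0$ and $s_0=\langle F,\nu\rangle$, the first assertion follows.

Let now $u$ solve \eqref{pb}. The factors $\Delta v_t$ and $|\nabla v_t|^2-1$ vanish at $t=0$, so only their derivatives contribute to $j''(0)$. We have $\dot v_0=\psi$. On $\pa D$ the function $|\nabla u|^2$ is constant, and $u_{\nu\nu}=-Hu_\nu$ because $u$ is harmonic and vanishes on $\pa D$. Hence
\[
\frac{d}{dt}\Big|_{t=0}\big(|\nabla v_t|^2\circ\Phi_t\big)=2\langle\xi,\psi_\nu\rangle-2Hs_0\qquad\text{on }\pa D .
\]
Since $\psi=-s_0\xi$ on $\pa D$, we obtain
\[
j''(0)=-2\int_D\langle\Delta\psi,\psi\rangle\,dx-2\int_{\pa D}\big(\langle\psi,\psi_\nu\rangle+H|\psi|^2\big)\,d\sigma=2\,Q(\psi).
\]
Finally, every smooth compactly supported $\psi$ with $\psi=\varphi\xi$ on $\pa D$ arises in this way: take $F=-\varphi\nu$ on $\pa D$ and $\zeta=\psi+(\nabla u)F$.
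\end{proof}

\subsection{Rows and columns of the Jacobian matrix}
Let $u$ solve \eqref{pb}. We say that a locally Lipschitz map $\overline D\to\RR^m\times\rn$ is \emph{admissible} if on $\pa D$ its first component is parallel to $\xi$ and its second component is parallel to $\nu$. A matrix valued map is admissible if its columns are. From now on
\[
X=\widehat{\nabla u},\qquad Y=\abs X=\begin{pmatrix}S&0\\0&M\end{pmatrix},
\]
with $S$ and $M$ as in \eqref{defSM}. By \eqref{AY} and \eqref{bdry}, $Y$ is admissible, and so is $XT$ for every constant matrix $T$.

\begin{lemma}\label{lem_jacobi}
For every constant matrix $T$ and every compactly supported admissible matrix valued map $Z$, we have $Q(XT,Z)=0$.
\end{lemma}

\begin{proof}
A column of $XT$ has the form $h=(\pa_eu,\nabla\langle a,u\rangle)$ with $e\in\rn$ and $a\in\RR^m$. It is harmonic, so for the corresponding column $z$ of $Z$ we have
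\[
Q(h,z)=-\int_{\pa D}\langle h_\nu+Hh,z\rangle\,d\sigma .
\]
It is therefore enough to show that $h_\nu+Hh$ is orthogonal to $(\xi,0)$ and to $(0,\nu)$.

The scalar product with $(0,\nu)$ is $\langle a,u_{\nu\nu}+Hu_\nu\rangle=0$. For the other one, let $e'$ be the tangential part of $e$. Since $\nabla u$ annihilates tangent vectors, differentiating $\xi=(\nabla u)\nu$ along $\pa D$ gives $\pa_{e'}\xi=\nabla^2u(e',\nu)$. Hence
\[
\pa_\nu\pa_eu+H\,\pa_eu=\pa_{e'}\xi+\langle e,\nu\rangle(u_{\nu\nu}+Hu_\nu)=\pa_{e'}\xi ,
\]
and this vector is orthogonal to $\xi$ because $|\xi|=1$ on $\pa D$.
\end{proof}

\section{Step 1 - Integral inequalities for $S$ and $M$}\label{sect_step1}

Given a constant $m\times N$ matrix $R$, we set
\[
\Psi=S-\nabla u\,R^T,\qquad\Theta=M-\nabla u^TR,
\]
so that $e_R(\nabla u)=|\Psi|^2+|\Theta|^2$. On $\pa D$ the columns of $\Psi$ are parallel to $\xi$ and those of $\Theta$ are parallel to $\nu$. The following lemma does not require stability.

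\begin{lemma}\label{lem_key}
Let $u$ solve \eqref{pb}. For every $R$ and every compactly supported Lipschitz function $\eta$ on $\rn$,
\begin{equation}\label{key}
Q(\eta\Psi)+Q(\eta\Theta)\le2\int_De_R(\nabla u)\,|\nabla\eta|^2dx .
\end{equation}
\end{lemma}

\begin{proof}
Let $T=\widehat R$ and $Z=Y-XT$. By \eqref{hat}, $Z$ is block diagonal with blocks $\Psi$ and $\Theta$. So the left hand side of \eqref{key} is
\[
Q(\eta Z)=Q(Z,\eta^2Z)+\int_D|Z|^2|\nabla\eta|^2dx ,
\]
and we have to prove that
\begin{equation}\label{key2}
Q(Z,\eta^2Z)\le\int_D|Z|^2|\nabla\eta|^2dx .
\end{equation}

The maps $\eta^2Z$, $\eta^2X$ and $\eta^2Y$ are admissible. Lemma \ref{lem_jacobi} gives
\[
Q(XT,\eta^2Z)=Q(X,\eta^2X)=Q(XT,\eta^2Y)=0,
\]
and therefore
\begin{equation}\label{split}
Q(Z,\eta^2Z)=\big[Q(Y,\eta^2Y)-Q(X,\eta^2X)\big]-\big[Q(Y,\eta^2XT)-Q(\eta^2Y,XT)\big].
\end{equation}
Let
\[
\delta=\Big(\sum_k\big(|\pa_kX|^2-|\pa_kY|^2\big)\Big)^{1/2},
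\]
which is defined almost everywhere by Lemma \ref{lem_abs}. Since $|Y|^2=|X|^2$ in $\overline D$, we also have $Y:\pa_kY=X:\pa_kX$ almost everywhere. Hence, in the first bracket of \eqref{split}, the boundary integrals cancel and so do the terms containing $\nabla\eta$. This leaves
\[
Q(Y,\eta^2Y)-Q(X,\eta^2X)=-\int_D\eta^2\delta^2dx .
\]
In the second bracket only the terms containing $\nabla\eta$ remain:
\begin{align*}
Q(Y,\eta^2XT)-Q(\eta^2Y,XT)&=\int_D\sum_k\pa_k(\eta^2)\,\big(\pa_kY:(XT)-Y:(\pa_kX\,T)\big)\,dx\\
&=\int_D\sum_k\pa_k(\eta^2)\,(X\,\pa_kY-Y\,\pa_kX):T\,dx .
\end{align*}
By \eqref{ineq_abs}, the last integrand is at most $2|\eta|\,|\nabla\eta|\,\delta\,|Z|$ in absolute value. Thus
\[
Q(Z,\eta^2Z)\le\int_D\big(2|\eta|\,\delta\,|\nabla\eta|\,|Z|-\eta^2\delta^2\big)\,dx ,
\]
and \eqref{key2} follows.
\end{proof}

Combining Lemma \ref{lem_key} with stability and with the identity for $S_2$, we obtain an estimate for the function
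\[
\tau=\|\nabla u\|_*=\tr M .
\]

\begin{cor}\label{cor_cacc}
Let $u$ be a stable solution of \eqref{pb}. For $R$ and $\eta$ as in Lemma \ref{lem_key},
\begin{equation}\label{cacc}
\int_D\eta^2|\nabla\tau|^2dx\le6N\int_De_R(\nabla u)\,|\nabla\eta|^2dx .
\end{equation}
\end{cor}

\begin{proof}
Let $I$ be the integral on the right hand side, and let $\cD$ act on a matrix column by column. By \eqref{stab}, $Q(\eta\Psi)\ge0$. So Lemmas \ref{lem_S2} and \ref{lem_key} give
\[
\int_D|\cD(\eta\Theta)|^2dx=Q(\eta\Theta)\le2I .
\]
The columns of $\nabla u^TR$ are gradients of harmonic functions, whence $\cD\Theta=\cD M$. From \eqref{leibniz} and the triangle inequality in $L^2(D)$,
\[
\int_D\eta^2|\cD M|^2dx\le(1+\sqrt2)^2I\le6I .
\]
Since $M$ is symmetric,
\[
\pa_k\tau=\sum_j\pa_jM_{jk}+\sum_{j\ne k}(\pa_kM_{jj}-\pa_jM_{kj}).
\]
The first sum is the divergence of the $k$-th column. Each term of the second sum is, up to sign, a component of the curl of the $j$-th column. So $\pa_k\tau$ is a signed sum of $N$ components of $\cD M$, and different values of $k$ use different components. Hence $|\nabla\tau|^2\le N|\cD M|^2$, and \eqref{cacc} follows.
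\end{proof}

\section{Steps 2 and 3 - Proofs of the theorems}\label{sect_final}

Step 2 is Lemma \ref{lem_const} and Step 3 is Lemma \ref{lem_grad}. We prove Theorem \ref{thm_gen} first and deduce the other results from it.

\subsection{Proof of Theorem \ref{thm_gen}}
In this subsection $D$ and $u$ are as in the statement of Theorem \ref{thm_gen}.

\begin{lemma}\label{lem_const}
If $u$ is stable and \eqref{growth} holds for some $R$, then $\tau=1$ in $D$.
\end{lemma}

\begin{proof}
For $r>2$, let $\eta=1$ in $B_r$, $\eta=\log(r^2/|x|)/\log r$ in $B_{r^2}\setminus B_r$, and $\eta=0$ elsewhere. By \eqref{growth}, the integral of $e_R(\nabla u)|x|^{-2}$ over $D\cap(B_{2\rho}\setminus B_\rho)$ is bounded uniformly for $\rho\ge1$. The set $B_{r^2}\setminus B_r$ is covered by $O(\log r)$ such annuli. Hence \eqref{cacc} gives
\[
\int_{D\cap B_r}|\nabla\tau|^2dx\le\frac{C}{\log r},
\]
with $C$ independent of $r$. Letting $r\to\infty$, we find that the locally Lipschitz function $\tau$ is constant in $D$. It is continuous in $\overline D$, and it equals $1$ on $\pa D$ by \eqref{bdry}.
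\end{proof}

\begin{lemma}\label{lem_grad}
If $\tau=1$ in $D$, then assertion {\rm(b)} of Theorem \ref{thm_gen} holds.
\end{lemma}

\begin{proof}
Fix $x_0\in D$ and let $R$ be a polar factor of $\nabla u(x_0)$. The harmonic function $R:\nabla u$ is at most $\tau=1$ in $D$ and equals $1$ at $x_0$. By the strong maximum principle it is identically $1$. So $R$ is a polar factor of $\nabla u(x)$ for every $x\in D$.

Let $v=R^Tu$. By \eqref{polar}, $\nabla v=M$ and $\nabla u=RM$. Since $u$ and $v$ vanish on $\pa D$, we get $u=Rv$. In particular $R^TRv=v$, so that $R$ is isometric on the span of the values of $v$.

We extend $v$ by zero outside $D$. The extension is Lipschitz, and its Jacobian matrix $M\chi_D$ is symmetric and positive semidefinite, with trace $\chi_D$. Hence $v=\nabla w$ for a convex function $w\in C^{1,1}(\rn)$ with $\Delta w=\chi_D$.

The closed convex set $K=\{\nabla w=0\}$ is the set of minimum points of $w$. It contains $\rn\setminus D$, so it has nonempty interior and is the closure of its interior. This interior does not meet $D$, where $\Delta w=1$. Since $D$ is open, we conclude that $K=\rn\setminus D$. Normalizing $w$ so that $w=0$ on $K$, we have $D=\{w>0\}$.
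\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_gen}]
Lemmas \ref{lem_const} and \ref{lem_grad} show that (a) implies (b).

Assume (b). We may suppose that $R$ vanishes on the orthogonal complement of the span of the values of $\nabla w$. Then $R$ has operator norm $1$ and $R^Tu=\nabla w$. Moreover $\nabla u^T\nabla u=(\nabla^2w)^2$, and $w$ is convex, so that $\|\nabla u\|_*=\Delta w=R:\nabla u$. By \eqref{polar}, $e_R(\nabla u)=0$, and \eqref{growth} holds.

On $\pa D$ the matrix $\nabla^2w=R^T\xi\otimes\nu$ is symmetric and has trace $1$, whence $R^T\xi=\nu$. If $\psi$ is as in \eqref{stab}, then $R^T\psi$ is parallel to $\nu$ on $\pa D$ and has the same length as $\psi$ there. By Lemma \ref{lem_S2}, $Q(\psi)\ge Q(R^T\psi)\ge0$.
\end{proof}

If $w$ is the global solution vanishing on an ellipsoid, then $\nabla w$ is harmonic outside and zero on the boundary, where consequently $\nabla^2w=\nu\otimes\nu$. So $\nabla w$ solves \eqref{pb}, and we have just seen that it is stable. This proves the converse stated after Theorem \ref{thm_ext}.

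\subsection{Proof of Theorems \ref{thm_ext} and \ref{thm_plane}}

\begin{proof}[Proof of Theorem \ref{thm_ext}]
On a bounded component of $D$ we would have $u=0$, against $|u_\nu|=1$. Hence $D$ is connected.

We check \eqref{growth}. If $N=2$, it holds with $R=0$ because $\nabla u$ is bounded. If $N\ge3$, the bounded harmonic function $\nabla u$ has a limit $A$ at infinity, and $\nabla u=A+O(|x|^{2-N})$. Let $R$ be a polar factor of $A$. Since $e_R(A)=0$ and $e_R^{1/2}$ is Lipschitz, $e_R(\nabla u)=O(|x|^{4-2N})$, and the integral in \eqref{growth} is $O(\rho)$.

Thus assertion (b) of Theorem \ref{thm_gen} holds, and $\overline\Omega=\{w=0\}$ is an ellipsoid by Theorem \ref{thm_obst}. The values of $\nabla w$ span $\rn$, since otherwise $w$ would be constant in some direction and $\{w=0\}$ would be unbounded. So the linear map in (b) is an isometry of $\rn$ into $\RR^m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_plane}]
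Condition \eqref{growth} holds with $R=0$. By Theorems \ref{thm_gen} and \ref{thm_obst}, $\RR^2\setminus D$ is a half-plane, a strip, or a convex region bounded by an ellipse or a parabola. The strip is excluded because $D$ is connected.
\end{proof}

\subsection{Proof of Theorem \ref{thm_pol}}
Let $A=B^{1/2}$ and $\mathcal E(\Omega)=\tr(B\,\Pol(\Omega))$. Applying \eqref{defP} to the rows of $A$, we have
\begin{equation}\label{defE}
\mathcal E(\Omega)=\min\Big\{\int_{\rn}|\nabla v-A|^2dx\ :\ v-Ax\in\dot H^1(\rn;\rn),\ v\text{ is constant on }\Omega\Big\}.
\end{equation}
For $V\in\dot H^1(\rn;\rn)$ we have $\int|\nabla V|^2=\int|\cD V|^2\ge\int(\diver V)^2$. With $V=v-Ax$, this gives Schiffer's inequality in the weighted form
\begin{equation}\label{schiffer}
\mathcal E(\Omega')\ge(\tr A)^2\,|\Omega'|\qquad\text{for every bounded open set }\Omega' .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_pol}]
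By \eqref{schiffer}, $\mathcal E(\Omega)>0$. After multiplying $B$ by a positive constant we may assume that $\mathcal E(\Omega)=|\Omega|$. Let $u$ be the minimizer in \eqref{defE}, minus its constant value on $\Omega$. It is harmonic in $D=\rn\setminus\overline\Omega$, smooth up to $\pa D$ and zero on $\pa D$. Since $\nabla u-A$ is harmonic and square integrable in $D$, $\nabla u$ is bounded and tends to $A$ at infinity.

We claim that $u$ is a stable solution of \eqref{pb}. Consider a variation \eqref{defj}, with $\overline\Omega\subset B_\rho$. Choose $\lambda_t>0$ so that $\lambda_t\Phi_t(\Omega)$ has the volume of $\Omega$. Then $\lambda_t\Phi_t\to id$ in $C^k(\overline\Omega)$ as $t\to0$. Since $\mathcal E$ and the volume are both homogeneous of degree $N$ under dilations, local minimality gives
\[
\mathcal E(\Phi_t(\Omega))\ge|\Phi_t(\Omega)|\qquad\text{for small }t .
\]
Up to an additive constant, the map $v_t$, extended by zero, is a competitor for $\mathcal E(\Phi_t(\Omega))$. Moreover $v_t-u$ has compact support, so that $\int A:\nabla(v_t-u)\,dx=0$. Therefore
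\[
j(t)-j(0)=\Big(\int_{\rn}|\nabla v_t-A|^2dx-|\Phi_t(\Omega)|\Big)-\big(\mathcal E(\Omega)-|\Omega|\big)\ge0 .
\]
Hence $j'(0)=0$ and $j''(0)\ge0$, and the claim follows from Lemma \ref{lem_var}.

By Theorem \ref{thm_ext}, $\Omega$ is an ellipsoid and $\nabla u=R\,\nabla^2w$ with $R$ orthogonal. At infinity this reads $A=RL$, with $L$ as in \eqref{demag}. Then $A^2=L^2$, and so $A=L$. It follows that $B$ is positive definite and that $\tr A=1$. Thus $\Omega$ attains equality in \eqref{schiffer} and is a global minimizer. If $B$ is a multiple of the identity, so is $L$, and $\Omega$ is a ball.
\end{proof}

\appendix

\section{The role of the assumptions}\label{app}

\emph{Stability.} Outside the unit ball, the scalar function $(1-|x|^{2-N})/(N-2)$, or $\log|x|$ if $N=2$, solves \eqref{pb} and has bounded gradient. It does not have the form given in Theorem \ref{thm_ext}. In the plane, the domain $\{|x_2|<\pi/2+\cosh x_1\}$ carries a scalar solution with bounded gradient \cite{HHP}, and it is not in the list of Theorem \ref{thm_plane}.

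\smallskip
\emph{The bound on the gradient.} We construct stable solutions with quadratic growth outside planar sets which are not ellipses. We identify $\RR^2$ with $\mathbb C$ and write $z=re^{i\theta}$. For $0\le\ep<1/2$, the function $f(z)=z+\ep z^{-2}$ maps $\{r>1\}$ conformally onto a smooth exterior domain $D$. For $\ep>0$ the curve $\pa D$ has threefold symmetry and is not a circle, so it is not an ellipse. Let
\[
U=\tfrac14(r^2-r^{-2})e^{2i\theta}-\ep\,(r-r^{-1})e^{-i\theta},\qquad u=U\circ f^{-1}.
\]
On $\{r=1\}$ we have $U=0$ and $U_r=e^{2i\theta}f'$. Hence $u$ solves \eqref{pb} with $m=2$, and $\xi\circ f=e^{2i\theta}f'/|f'|$.

Let $\psi$ be as in \eqref{stab}, and write $\psi\circ f=\varphi\,(\xi\circ f)$ on the unit circle, with $\varphi$ real. We denote Fourier coefficients by a subscript $l$. By conformal invariance and Dirichlet's principle,
\[
Q(\psi)\ge q_\ep(\varphi):=2\pi\sum_{l\in\mathbb Z}|l|\,\big|(\varphi\,(\xi\circ f))_l\big|^2-\int_0^{2\pi}\operatorname{Re}\Big(1+\frac{zf''}{f'}\Big)\varphi^2d\theta .
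\]
Since $|\varphi_l|=|\varphi_{-l}|$, we have
\[
q_0(\varphi)=2\pi\sum_{l\in\mathbb Z}\big(\max\{|l|,2\}-1\big)|\varphi_l|^2 ,
\]
which is coercive in $H^{1/2}$ of the circle. As $\ep\to0$, $f'$ tends to $1$ smoothly on the circle, so $q_\ep\to q_0$ in the norm of bounded quadratic forms on $H^{1/2}$. Therefore $u$ is stable for small $\ep>0$.

\begin{thebibliography}{99}

\bibitem{AY} H. Araki, S. Yamagami, \emph{An inequality for Hilbert--Schmidt norm}, Comm. Math. Phys. 81 (1981), 89--96.

\bibitem{BdC} J. L. Barbosa, M. do Carmo, \emph{Stability of hypersurfaces with constant mean curvature}, Math. Z. 185 (1984), 339--353.

\bibitem{BC} C. Bianchini, G. Ciraolo, \emph{Wulff shape characterizations in overdetermined anisotropic elliptic problems}, Comm. Partial Differential Equations 43 (2018), 790--820.

\bibitem{BNST} B. Brandolini, C. Nitsch, P. Salani, C. Trombetti, \emph{Serrin-type overdetermined problems: an alternative proof}, Arch. Ration. Mech. Anal. 190 (2008), 267--280.

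\bibitem{CJK} L. A. Caffarelli, D. Jerison, C. E. Kenig, \emph{Global energy minimizers for free boundary problems and full regularity in three dimensions}, Contemp. Math. 350 (2004), 83--97.

\bibitem{CSY} L. A. Caffarelli, H. Shahgholian, K. Yeressian, \emph{A minimization problem with free boundary related to a cooperative system}, Duke Math. J. 167 (2018), 1825--1882.

\bibitem{CFFS} H. Chan, X. Fern\'andez-Real, A. Figalli, J. Serra, \emph{Global stable solutions to the free boundary Allen--Cahn and Bernoulli problems in 3D are one-dimensional}, preprint (2025).

\bibitem{CS} A. Cianchi, P. Salani, \emph{Overdetermined anisotropic elliptic problems}, Math. Ann. 345 (2009), 859--881.

\bibitem{DF} E. DiBenedetto, A. Friedman, \emph{Bubble growth in porous media}, Indiana Univ. Math. J. 35 (1986), 573--606.

\bibitem{Di} P. Dive, \emph{Attraction des ellipso\"ides homog\`enes et r\'eciproques d'un th\'eor\`eme de Newton}, Bull. Soc. Math. France 59 (1931), 128--140.

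\bibitem{EFW} S. Eberle, A. Figalli, G. S. Weiss, \emph{Complete classification of global solutions to the obstacle problem}, Ann. of Math. 201 (2025), 167--224.

\bibitem{EK} M. Eichmair, T. Koerber, \emph{Weakly stable solutions of Serrin's problem}, arXiv:2608.19986.

\bibitem{FS} A. Friedman, M. Sakai, \emph{A characterization of null quadrature domains in $\rn$}, Indiana Univ. Math. J. 35 (1986), 607--610.

\bibitem{HHP} L. Hauswirth, F. H\'elein, F. Pacard, \emph{On an overdetermined elliptic problem}, Pacific J. Math. 250 (2011), 319--334.

\bibitem{KW} N. Kamburov, K. Wang, \emph{Nondegeneracy for stable solutions to the one-phase free boundary problem}, Math. Ann. 388 (2024).

\bibitem{KM} H. Kang, G. W. Milton, \emph{Solutions to the P\'olya--Szeg\H{o} conjecture and the weak Eshelby conjecture}, Arch. Ration. Mech. Anal. 188 (2008), 93--116.

\bibitem{KS} R. V. Kohn, G. Strang, \emph{Optimal design and relaxation of variational problems, I}, Comm. Pure Appl. Math. 39 (1986), 113--137.

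\bibitem{KL} D. Kriventsov, F. Lin, \emph{Regularity for shape optimizers: the nondegenerate case}, Comm. Pure Appl. Math. 71 (2018), 1535--1596.

\bibitem{Liu} L. P. Liu, \emph{Solutions to the Eshelby conjectures}, Proc. R. Soc. A 464 (2008), 573--594.

\bibitem{MTV} D. Mazzoleni, S. Terracini, B. Velichkov, \emph{Regularity of the free boundary for the vectorial Bernoulli problem}, Anal. PDE 13 (2020), 741--764.

\bibitem{PS} G. P\'olya, G. Szeg\H{o}, \emph{Isoperimetric Inequalities in Mathematical Physics}, Princeton University Press, 1951.

\bibitem{Re} W. Reichel, \emph{Radial symmetry for elliptic boundary-value problems on exterior domains}, Arch. Ration. Mech. Anal. 137 (1997), 381--394.

\bibitem{Rei} R. C. Reilly, \emph{Applications of the Hessian operator in a Riemannian manifold}, Indiana Univ. Math. J. 26 (1977), 459--472.

\bibitem{Sa} M. Sakai, \emph{Null quadrature domains}, J. Analyse Math. 40 (1981), 144--154.

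\bibitem{Sch} M. Schiffer, \emph{Sur la polarisation et la masse virtuelle}, C. R. Acad. Sci. Paris 244 (1957), 3118--3121.

\bibitem{Se} J. Serrin, \emph{A symmetry problem in potential theory}, Arch. Ration. Mech. Anal. 43 (1971), 304--318.

\bibitem{SV} G. Siclari, B. Velichkov, \emph{A rigidity result for a global vectorial free boundary problem with a linear datum}, arXiv:2609.34747.

\bibitem{SZ} P. Sternberg, K. Zumbrun, \emph{Connectivity of phase boundaries in strictly convex domains}, Arch. Ration. Mech. Anal. 141 (1998), 375--400.

\bibitem{We} H. F. Weinberger, \emph{Remark on the preceding paper of Serrin}, Arch. Ration. Mech. Anal. 43 (1971), 319--320.

\end{thebibliography}

\end{document}
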